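# Khovanov homology, link splitting, and the orientation of knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Khovanov homology can distinguish a knot from its reverse. The reduced rational Khovanov homology $N$ of a knot carries Sano's operator $e$, and the link splitting deformation of the 2-cable determines a filtration of $N\otimes N$. We prove that these data together form an invariant of oriented knots, and that it detects the non-invertibility of infinitely many hyperbolic alternating knots. For these knots the filtration encodes a cup product, and $e$ encodes a symplectic form on the first homology of the Seifert surface.

## 1. Introduction

Let $K^r$ denote an oriented knot $K$ with its orientation reversed. Trotter [Tr] showed that $K$ and $K^r$ need not be isotopic. The Jones polynomial and the other quantum invariants of simple Lie algebras cannot see the difference; see Kuperberg [Ku]. It is natural to ask whether a categorified quantum invariant can. The Khovanov complex [Kh] of a diagram is unchanged by reversal, so a positive answer must use further structure on it.

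We give a positive answer using two such structures. Let $N(K)$ be the reduced Khovanov homology of $K$ over $\mathbb Q$. The first structure is Sano's operator $e$ on $N(K)$ [Sa], an analogue of an operator of Gorsky, Hogancamp and Mellit [GHM]. The second comes from the Batson–Seed deformation [BS] of the 2-cable of $K$. Inverting the deformation parameter $y$ lets the two strands be pulled apart. The deformed homology therefore determines a graded $\mathbb Q[y]$-lattice
$$\mathcal L(K)\subset \big(N(K)\otimes N(K)\big)[y,y^{-1}],$$
or equivalently a filtration of $N(K)\otimes N(K)$.

An *isomorphism of triples* $(N,e,\mathcal L)\to(N',e',\mathcal L')$ is a bigraded isomorphism $\sigma:N\to N'$ such that $\sigma e=e'\sigma$ and $(\sigma\otimes\sigma)\mathcal L=y^i\mathcal L'$ for some integer $i$.

**Theorem 1.1.** *The isomorphism class of $(N(K),e,\mathcal L(K))$ is an invariant of the oriented knot $K$.*

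**Theorem 1.2.** *For each $n\ge1$ there is a hyperbolic alternating knot $K_n$, with $6n+12$ crossings, such that the triples of $K_n$ and $K_n^r$ are not isomorphic.*

We know of no earlier invariant derived from Khovanov homology that distinguishes a knot from its reverse. Other methods do. The flyping theorem [MT] decides the question for alternating knots, and Kim and Livingston [KL] detect reversal with the Heegaard Floer homology of branched covers. Finite type invariants detect the orientation of 2-component string links [DK]. Our result does not address the corresponding question for finite type invariants of knots.

The operator alone is not enough. Reversal replaces $e$ by $-e$, and these are conjugate by $(-1)^{\lfloor h/2\rfloor}$, where $h$ is the homological grading. The lattice rules out this conjugation, because it forces $\sigma$ to respect a product. The main calculation can be summarized as follows.

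**Theorem 1.3** (Theorem 5.1 and Proposition 5.5). *Let $K$ be a negative special alternating knot whose Seifert graph $G$ is simple and 2-connected. Then $\mathcal L(K)$ determines a product on the top diagonal of $N(K)$ in homological degrees $0,-1,-2,-3$. Degree $-1$ is $H_1(G;\mathbb Q)$, and $e\cdot1$ is a nondegenerate element of its exterior square.*

For the knots $K_n$, a multiplicative map sending $e\cdot1$ to $-e\cdot 1$ would produce a square root of $-1$ in $\mathbb Q$.

The lattice is closely related to Wedrich's spectral sequences from reduced colored homology to tensor powers of uncolored homology [We], and to the $y$-ification of Gorsky and Hogancamp [GH]. Our additional point is that one and the same isomorphism respects $e$ and, acting on both tensor factors, the lattice. The algebra in which the product is computed is a graph version of the Kříž–Totaro model for configuration spaces [Kr, To, BaS]. The relation between graph homology and extreme Khovanov homology is due to Helme-Guizon, Przytycki and Rong [HPR].

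Our calculation stops at degree $-3$, so it needs 4-cycles in $G$.

**Question 1.4.** Does the triple distinguish Trotter's pretzel knot $P(3,5,7)$ from its reverse?

**Organization.** Section 2 fixes conventions and proves a rigidity lemma for deformed tangle complexes. Sections 3 and 4 construct $e$ and $\mathcal L$ and show that they are natural under Reidemeister moves. Section 5 contains the calculations for special alternating knots. Section 6 deduces Theorem 1.1 and an obstruction to invertibility, which Section 7 applies to the knots $K_n$.

## 2. Tangle complexes and their deformations

### 2.1. Conventions

We use Bar-Natan's dotted cobordisms [BN, §11.2] over $\mathbb Q$. The associated Frobenius algebra is $A=\mathbb Q[X]/(X^2)$, with splitting map $1\mapsto X\otimes1+1\otimes X$, $X\mapsto X\otimes X$. Brackets denote graded commutators, and tensor products of maps follow the Koszul sign rule.

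A *state* of a tangle diagram $T$ is a set $I$ of crossings. The diagram $T_I$ has the 0-smoothing at the crossings in $I$ and the 1-smoothing at the others. With anticommuting symbols $g_c$, one for each crossing, the complex of $T$ is
$$[\![T]\!]=\bigoplus_I g_I\otimes T_I,\qquad d=\sum_c \frac{\partial}{\partial g_c}\otimes(\text{saddle at }c).$$
It is graded by the *depth* $k=|I|$ and by a *weight* $w$. Each $g_c$ and each saddle has weight $\frac12$, and a dot has weight $1$. Thus $d$ has bidegree $(-1,0)$. Up to shifts, $k=-h$ and $w=-q/2$ in the usual gradings.

Suppose $T$ lies in a strip and has one or two strands, running from bottom to top. Close each strand separately and take the Khovanov complex. Let $C(T)$ be its quotient by the generators in which a strand is labelled $X$, or in which the smoothing joins the two bottom endpoints. These generators are preserved by all cobordisms, so maps and homotopies of $[\![T]\!]$ pass to $C(T)$. Dots at endpoints act on $C(T)$ as zero.

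For a long knot diagram $D$, the complex $C(D)$ is the reduced Khovanov complex. We write $N(D)$ for its homology.

### 2.2. Sliding dots

Let $X_p$ be the dot on an edge $p$, and let $\chi_c=g_c\otimes(\text{reverse saddle at }c)$. The $\chi_c$ have bidegree $(1,1)$, anticommute, and square to zero. If a strand enters $c$ along $p$ and leaves along $q$, then
$$[d,\chi_c]=X_p+X_q,\qquad (X_p-X_q)\chi_c=0.$$
The first identity is neck cutting. The second holds because both dots lie on the saddle.

Orient $T$ and give it a checkerboard shading. Put $\varepsilon(p)=1$ if the region to the left of $p$ is shaded, and $\varepsilon(p)=-1$ otherwise. Set $x_p=\varepsilon(p)X_p$. To the above passage through $c$ assign the operator $\xi=\varepsilon(p)\chi_c$. Then
$$[d,\xi]=x_p-x_q,\qquad (x_p+x_q)\xi=0. \tag{2.1}$$
The two edges entering a crossing have opposite signs. Hence *the two passages through a crossing have opposite operators $\xi$.*

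### 2.3. The deformation

Color each strand red or blue. A crossing is *mixed* if both colors meet there, and a *self-crossing* otherwise. Let $\Xi$ be the sum of the operators $\xi$ over all blue passages. Only mixed crossings contribute to it.

Following [BS], give $[\![T]\!]_y=[\![T]\!]\otimes\mathbb Q[y]$ the differential
$$d_y=d+y\,\Xi,\qquad \deg y=(-2,-1).$$
By (2.1), $d_y^2$ is $y$ times a signed sum of dots at the blue endpoints. So for a diagram in a strip we obtain an honest complex $C_y(T)$.

Suppose $T'$ is obtained from $T$ by changing a mixed crossing, at which $\Xi$ has the sign $\varepsilon$. Define
$$\kappa:[\![T']\!]_y\to[\![T]\!]_y \tag{2.2}$$
to be the identity on the smoothing that is the 1-smoothing for $T$, and $\varepsilon y$ on the other smoothing. This is a homogeneous chain map. It becomes an isomorphism when $y$ is inverted.

### 2.4. Rigidity

Call a tangle *trivial* if it consists of boundary-parallel arcs. The following is Bar-Natan's argument for simple tangles [BN, §8], extended to the deformation.

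**Lemma 2.1.**

1. *Suppose that $\operatorname{Hom}([\![T]\!],[\![T']\!])$ has homology in a single depth. Deform both complexes over $\mathbb Q[y]$, with the same $d_y^2$. Then each class in that homology has a unique homogeneous lift to the deformed homology.*
2. *Isotopic diagrams of a trivial tangle have homotopy equivalent complexes, deformed or not. A homogeneous equivalence is unique up to homotopy and a nonzero scalar. After $y$ is inverted, it is unique up to homotopy, a scalar and a power of $y$.*

*Proof.* In (1), the deformed Hom is a complex. Its $y$-adic spectral sequence starts from classes whose depths all have the same parity, so it collapses. The deformed homology is therefore the undeformed homology tensored with $\mathbb Q[y]$.

A trivial tangle with $m$ arcs is obtained from a crossingless one by adding crossings along the boundary, and adding such a crossing is an invertible operation on complexes. Its endomorphism complex therefore has homology $A^{\otimes m}$. This homology lies in depth zero and nonnegative weights, and its weight zero part is spanned by the identity.

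By (1), Reidemeister equivalences and their inverses lift to inverse equivalences. The only invertible homogeneous classes in $A^{\otimes m}[y^{\pm1}]$ are the nonzero multiples of $y^i\cdot\mathrm{id}$. This proves (2). ∎

## 3. The operator $e$

Let $D$ be an oriented long knot diagram. Let $\xi_1,\dots,\xi_{2n}$ be the operators of its passages, in order, so that $\sum\xi_i=0$. Define
$$e=\sum_{i<j}\xi_i\xi_j .$$
This is the operator of [GHM, Sa]. We include the proofs of its properties because its sign matters here.

Consider a consecutive run of passages, with signed dots $a$ at its start and $b$ at its end. Telescoping (2.1) gives
$$\Big[d,\sum_{i<j}\xi_i\xi_j\Big]=(a+b)\sum_i\xi_i. \tag{3.1}$$
Hence $e$ is a chain map of bidegree $(2,2)$. It is quadratic in the $\xi_i$, so it does not depend on the shading. Reversing the orientation keeps each $\xi_i$ and reverses their order. So *reversal replaces $e$ by $-e$.*

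**Proposition 3.1.** *The isomorphism $\varphi:N(D)\to N(D')$ of a Reidemeister move commutes with $e$.*

*Proof.* Number the strands in the disk of the move in the order in which the knot visits them. Let $\zeta_s$ be the sum of the $\xi_i$ along strand $s$, and let $a_s,b_s$ be the signed dots at its two ends. The passages inside the disk sum to zero, and so do those outside. Hence
$$e=e_{\rm in}+\sum_s\Pi_s\zeta_s+e_{\rm out}.$$
Here $e_{\rm in}$ and $e_{\rm out}$ collect the pairs of passages lying both inside or both outside the disk, and $\Pi_s$ is twice the sum of the outside passages preceding strand $s$.

On the reduced complex, (2.1) and (3.1) give
$$[d,\Pi_s]=\pi_s:=-2a_s-2\sum_{r<s}(a_r-b_r),\qquad [d,e_{\rm in}]=-\sum_s\pi_s\zeta_s .$$
The second identity already holds in the complex of the local tangle.

Shift gradings so that the local map $\varphi$ has degree zero. It commutes with boundary dots, and the local Hom complex has homology only in depth zero. The cycle $[\varphi,\zeta_s]$ has depth one, so it equals $[d,\varphi_s]$ for some local map $\varphi_s$. Then
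$$[\varphi,e]+\Big[d,\sum_s\Pi_s\varphi_s\Big]=[\varphi,e_{\rm in}]+\sum_s\pi_s\varphi_s .$$
The right side is local and has depth two. It is a cycle, by the formula for $[d,e_{\rm in}]$. It is therefore a boundary. ∎

## 4. A lattice from the 2-cable

### 4.1. Layered diagrams

A *layered diagram* $(R,B)$ consists of a red and a blue long knot diagram in one strip. The red endpoints are on the left, and blue passes over red at every mixed crossing. We leave the leftmost region unshaded.

Planar isotopies of $R$ and $B$ can move them into the left and right halves of the strip. Generically this is a sequence of *mixed moves*. These are second Reidemeister moves between the two colors, and third moves in which a strand of one color passes a self-crossing of the other. Reading the sequence backwards and applying Lemma 2.1, we obtain a homogeneous homotopy equivalence
$$S:\big(C(R)\otimes C(B)\big)[y]\to C_y(R,B).$$

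For a set $I$ of self-crossings, the states containing no self-crossing outside $I$ span a subcomplex. Call a map *filtered* if it respects all these subcomplexes.

**Lemma 4.1.**

1. *The map $S$ can be chosen filtered, so that modulo $y$ it induces the map of an isotopy on each smoothing of the self-crossings.*
2. *Up to homotopy and a nonzero scalar, $S$ is independent of the sequence of mixed moves.*
3. *Up to homotopy and a nonzero scalar, $S$ commutes with a Reidemeister move of one color performed in a disk disjoint from the other color.*

*Proof.* (1) Only a third move needs an argument. Its two sides are cones of saddles $T_0\to T_1$ and $T_0'\to T_1'$ at the self-crossing, and $T_i$ is isotopic to $T_i'$. At $y=0$ the resulting square commutes up to sign and homotopy [BN, §8].

The complex $\operatorname{Hom}([\![T_0]\!],[\![T_1']\!])$ is that of an unlink, so its homology lies in a single depth. The saddle is a nonzero class there, since its composite with the reverse saddle is a sum of dots on two different arcs. By Lemma 2.1(1), the deformed square also commutes up to sign and homotopy. The induced map of cones is the required equivalence.

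(2) Two choices differ by the self-equivalence $\alpha$ of $(C(R)\otimes C(B))[y]$ given by a loop of mixed moves. This map is homogeneous, hence of degree zero. By (1), it sends a state to a combination of its substates. Since $y$ has depth $-2$, it follows that $\alpha$ does not involve $y$ and preserves each state.

Follow a dot around the loop. Up to homotopy it changes sign each time it crosses the diagram of the other color, and it does so an even number of times. So on each state, $\alpha$ commutes with all dots and preserves weight. It is therefore a scalar there. Every edge map in the cube is nonzero, so these scalars agree.

(3) By (2), we may choose the planar isotopy. Shrink the disk of the move, and arrange that the other color meets it only when a single arc sweeps across it. Mixed moves outside the disk commute with the Reidemeister map. Each sweep takes place in a trivial tangle, so it commutes with the Reidemeister map up to a scalar by Lemma 2.1(2). ∎

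### 4.2. The lattice

A *marked diagram* is a long knot diagram $D$ with finitely many points labelled by integers. Let $P$ be its blackboard 2-cable, with the indicated number of full twists inserted at each mark. Color the left copy red and the right copy blue.

Changing mixed crossings turns $P$ into a layered diagram $L$. Composing $S$ with the maps (2.2) gives
$$\kappa S:\big(C(D)\otimes C(D)\big)[y]\to C_y(L)\to C_y(P).$$
This becomes a homotopy equivalence when $y$ is inverted.

**Definition 4.2.** The lattice $\mathcal L(D)\subset(N(D)\otimes N(D))[y^{\pm1}]$ is the image of $H(C_y(P))$ under $(\kappa S)^{-1}$.

**Proposition 4.3.** *Let $D$ and $D'$ be marked diagrams of the same oriented knot. There is a composite $\varphi:N(D)\to N(D')$ of Reidemeister isomorphisms such that $(\varphi\otimes\varphi)\mathcal L(D)=y^i\mathcal L(D')$ for some $i$.*

*Proof.* The two diagrams are related by moves of the following kinds:

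- (a) second and third Reidemeister moves;
- (b) exchanging a kink for a mark $\pm1$;
- (c) sliding a mark past a crossing, merging adjacent marks, or erasing a mark $0$;
- (d) adding a mark $\pm1$ next to the bottom endpoint.

In cases (c) and (d) we take $\varphi$ to be the identity.

In cases (a)–(c), both $P$ and $L$ change by isotopies of trivial tangles in a disk. Let $\varphi_P$ and $\varphi_L$ be the resulting equivalences over $\mathbb Q[y]$. By Lemma 2.1(2), $\varphi_P\kappa$ and $\kappa'\varphi_L$ agree up to homotopy, a scalar and a power of $y$.

The isotopy of $L$ can be built from mixed moves together with, in cases (a) and (b), one Reidemeister move of each color made away from the other color. By Lemma 4.1, $\varphi_LS$ is then homotopic to a nonzero multiple of $S'(\varphi\otimes\varphi)$. This gives the claim.

In case (d), a state contributes to $C_y(P')$ or $C_y(L')$ only if both new crossings are smoothed vertically. This identifies the new complexes with the old ones. For $L'$, the identification is a multiple of the map of a mixed move. Under these identifications, $\kappa'$ is $\pm\kappa$ or $\pm y\kappa$. ∎

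## 5. Some calculations for special alternating knots

Let $G$ be a simple, 2-connected, bipartite plane graph, with black and white vertices. Draw a circle around each vertex, counterclockwise for black and clockwise for white. Join the circles by a negative crossing along each edge. Assume that the resulting alternating diagram is a knot $K$.

Choose a *root* vertex, and cut its circle open to obtain a long knot diagram $D$. We identify the crossings of $D$ with the edges of $G$. The empty state consists of the vertex circles. Its generator $1$, with all labels equal to $1$, is given bidegree $(0,0)$. We shade the vertex disks.

### 5.1. The product

Let $\mathcal K$ be the graded commutative algebra on generators $X_v$ of bidegree $(0,1)$ and $g_c$ of bidegree $(1,1)$, modulo
$$X_v^2,\qquad X_{\rm root},\qquad g_c(X_v-X_w)\ \text{ for } c=vw,\qquad \partial g_Z\ \text{ for each cycle } Z .$$
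Here $\partial g_Z$ is the alternating sum of the monomials obtained by omitting one factor from $\prod_{c\in Z}g_c$. Put $dg_c=X_v+X_w$. This respects the relations. For the last one, removing two edges $c,c'$ from $Z$ leaves two components, and $dg_c$ and $dg_{c'}$ both act as the sum of the dots on these components.

For a set of edges $F$, let $C_F\subset C(D)$ be spanned by the states contained in $F$. If $F$ is a forest, then the circles of each state correspond to its components, and every edge map is a split. So $C_F$ is exactly the algebra defined as above for the graph with edge set $F$. Its homology lies in depth zero, since it is the complex of an unlink diagram with kinks. Write $m:C_F\otimes C_F\to C_F$ for its multiplication.

Every set of at most three edges is a forest. Let $\Lambda$ be the exterior algebra on the $g_c$. For $k\le3$, the part of $C(D)$ of bidegree $(k,k)$ is $\Lambda^k$. The only generators of bidegree $(k+1,k)$ are the 4-cycles with all labels $1$, and these have $k=3$. Write $Z^k\subset\Lambda^k$ for the cycles and $N^k$ for the homology in bidegree $(k,k)$. Then
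$$N^k=Z^k\quad(k\le2),\qquad N^3=Z^3\big/\langle\partial g_Z: Z\text{ a 4-cycle}\rangle . \tag{5.1}$$

Thus $N^k$ embeds in $H(\mathcal K)$ for $k\le 3$, and the exterior product defines products $N^i\otimes N^j\to N^{i+j}$ for $i+j\le3$. Orienting the edges from black to white identifies $\Lambda^1$ with the 1-chains of $G$, and $N^1$ with $H_1(G;\mathbb Q)$.

Put a mark $-2$ on each circle other than the root, and let $\mathcal L$ be the resulting lattice.

**Theorem 5.1.** *There is a sign $s=\pm1$ with the following property. Let $k\le3$, and let $z=\sum_r a_r\otimes b_r$ with $a_r\in N^{k-j_r}$ and $b_r\in N^{j_r}$. Then*
$$z\in y\mathcal L\iff\sum_r s^{j_r}a_rb_r=0\ \text{ in }N^k .$$

The proof takes three lemmas.

### 5.2. A map out of the cable

The empty state of the cable $P$ has two parallel circles for each vertex $v$. We call the one facing the neighboring vertices $v$, and the other $\bar v$. Let $\Gamma$ be the graph whose vertices are these circles and whose edges are the crossings of $P$.

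Over an edge $c=vw$ of $G$, the cable is the braid $(\sigma_2\sigma_1\sigma_3\sigma_2)^{-1}$. Its two crossings of type $\sigma_2$ are mixed and join $v$ to $w$. The other two are self-crossings, joining $v$ to $\bar v$ and $w$ to $\bar w$. The crossings at a mark join $v$ to $\bar v$.

If a state is a forest in $\Gamma$, its generators are monomials in dots and crossing symbols. Define $\rho:C(P)\to\mathcal K$ on such monomials by $X_v\mapsto X_v$ and $X_{\bar v}\mapsto-X_v$, sending the two mixed crossings over $c$ to $g_c$ and all other crossings to $0$. On all other states put $\rho=0$.

Let $P_F\subset C(P)$ be spanned by the states whose crossings lie at marks or over edges of $F$. For a forest $F$, the same formula defines a surjection $\rho:P_F\to C_F$.

**Lemma 5.2.** *The map $\rho$ is a chain map, and $\rho\,\Xi=0$.*

*Proof.* The formula for $\rho$ kills the generators that were divided out in defining $C(P)$. On forest states, the differential is given by the same rule as in $\mathcal K$, and $\rho(X_v+X_{\bar v})=0$.

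Suppose a state contains exactly one cycle $Z$ of $\Gamma$. The forest terms of its differential form a multiple of $\partial g_Z$. Either $Z$ has length two or it lies over a cycle of $G$, and in both cases $\rho(\partial g_Z)=0$. The differential of a state with more cycles has no forest terms. So $\rho$ is a chain map.

Next, $\rho\chi_{c'}=\rho(g_{c'})\rho$ for every crossing $c'$ of $P$, because monomials containing a cycle vanish in $\mathcal K$. Over an edge $c$, the blue strands enter the two mixed crossings in adjacent braid positions. Their signs are therefore opposite, and their contributions to $\rho\,\Xi$ cancel. ∎

### 5.3. The splitting map on forests

Let $\mathcal P$ be the poset of edge sets of size at most three. For $F_0\in\mathcal P$, let $\mathbb Q_{F_0}$ be the diagram on $\mathcal P$ that equals $\mathbb Q$ on the sets containing $F_0$ and is zero elsewhere. Such diagrams are projective.

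Sort states by the set of edges of $G$ they involve. This shows that the diagrams
$$F\mapsto C_F,\qquad C_F\otimes C_F,\qquad P_F,\qquad \ker(\rho:P_F\to C_F)$$
are complexes of projectives. Their colimits are the sums of these subcomplexes. Put $C'=\sum_{F\in\mathcal P}C_F$ and $P'=\sum_{F\in\mathcal P}P_F$.

**Lemma 5.3.** *Modulo $y$, a nonzero multiple of $\kappa S$ is homotopic to a map $\mu$ such that $\mu(C_F\otimes C_F)\subset P_F$ for all $F$. There are signs $s_1,s_2$ such that, as a map of diagrams on $\mathcal P$, the composite $\rho\mu$ is homotopic to*
$$a\otimes b\mapsto s_1^{w(a)}s_2^{w(b)}\,m(a\otimes b).$$

*Proof.* Set $y=0$ and choose $S$ filtered. Over an edge $c$, consider the local complex of $L$ and its subcomplex in which both self-crossings are 1-smoothed. This subcomplex is that of two cancelling crossings. It is the direct sum of a contractible complex and a copy of the crossingless tangle, embedded by the second Reidemeister map.

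Extend the projection onto the contractible summand to a graded map $r$ on the whole local complex, and let $\eta$ be a contraction of that summand. Then $p_c=1-[d,\eta r]$ is homotopic to the identity. It maps the subcomplex onto the copy of the crossingless tangle.

Exactly one of the two mixed crossings over $c$ is changed by $\kappa$. Hence $\kappa$ sends that copy isomorphically to the empty state over $c$. So $\mu=\kappa\circ(\bigotimes_cp_c)\circ S$ carries $C_F\otimes C_F$ into $P_F$.

On the empty state, $S$ induces the map of an isotopy. The same description of $\kappa$, applied also at the marks, shows that $\mu(1\otimes1)$ is a nonzero multiple of $1$. Rescale so that it equals $1$.

Isotopy maps commute with dots up to sign and homotopy. So in depth zero, $\rho\mu$ is multiplication preceded by substitutions $X_v\mapsto\pm X_v$ in each factor. Let $c=vw$ be an edge avoiding the root. The boundary $X_v+X_w$ must be sent to a boundary of $C_{\{c\}}$, so the signs at $v$ and $w$ agree. Since $G$ minus the root is connected, each factor has a single sign, $s_1$ or $s_2$.

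The two chain maps in the statement therefore agree in depth zero. Their source is a complex of projective diagrams, and their target has homology only in depth zero. By the comparison theorem they are homotopic. ∎

### 5.4. The cable in low degrees

**Lemma 5.4.** *The map $\rho:H(P')\to H(C')$ is injective in bidegree $(k,k)$ for $k\le3$.*

*Proof.* The complex $P_F$ is a tensor product over the components of the forest $F$, isolated vertices included. The root component contributes a 2-braid, whose homology is $\mathbb Q$, in depth zero.

Each other component contributes a negative torus link $T(2,-2n)$ with $n\ge2$. The standard complex of this link [Kh, §6.2] begins
$$A\otimes A\xleftarrow{\ \rm split\ }A\xleftarrow{\ 0\ }A\xleftarrow{\ 2X\ }A\xleftarrow{\ 0\ }A .$$
Through depth three, its homology consists of $1$ and $X$ in depth zero, a class $u$ of bidegree $(2,2)$ with $Xu=0$, and a class of bidegree $(3,4)$.

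The map $\rho:P_F\to C_F$ is an isomorphism on $H_0$. Write $H_p(\mathcal P;-)$ for the derived colimits. There is thus a spectral sequence from the groups
$$H_p\big(\mathcal P;\,F\mapsto H_q(P_F)\big),\qquad q>0,$$
to the homology of $\ker(\rho:P'\to C')$.

Let $i$ and $j$ range over the non-root components of $F$, and put
$$U(F)=\bigoplus_i\mathbb Q\,u_i,\qquad U'(F)=\bigoplus_{i\ne j}\mathbb Q\,X_ju_i .$$
The only terms that can contribute in bidegree $(k,k)$ with $k\le3$ are $H_0(\mathcal P;U)$ and $H_1(\mathcal P;U')$. We show that both vanish.

*The structure maps of $U$.* The class $u_v\in U(\emptyset)$ maps to zero in $U(F)$ if $v$ lies in the root component. We claim that otherwise it maps to a nonzero multiple of the class $u_i$ of its component.

The cable of that component is the closure of the twists $\sigma^{-4}$ at the mark of $v$, followed by a tangle isotopic to some $\sigma^{-2l}$ with $l\ge0$. The inclusion of the empty state of this tangle is a weight zero map from the identity tangle to $[\![\sigma^{-2l}]\!]$, and it is nonzero on $H_0$ of the closure. It is therefore homotopic to a nonzero multiple of the standard inclusion. The cone of $[\![\sigma^{-4}]\!]\to[\![\sigma^{-4-2l}]\!]$ is equivalent to a complex in depths at least five. This proves the claim.

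*Vanishing.* It follows that $U$ has a projective resolution
$$0\to\bigoplus_{c}\mathbb Q_{\{c\}}\to\bigoplus_{v\ne\rm root}\mathbb Q_\emptyset\to U\to0 .$$
An edge maps to a combination of its non-root endpoints, with nonzero coefficients. Since $G$ is connected, the induced map of colimits is onto. So $H_*(\mathcal P;U)$ is concentrated in degree one.

The diagram $V(F)=\langle X_v\rangle/\langle X_{\rm root},\ X_v+X_w: vw\in F\rangle$ has a resolution of the same form. Since $\mathbb Q_{\{c\}}\otimes\mathbb Q_{\{c'\}}=\mathbb Q_{\{c,c'\}}$, the tensor product of the two resolutions is a projective resolution of $V\otimes U$. So $H_*(\mathcal P;V\otimes U)$ is concentrated in degree two.

The action of dots gives a surjection $V\otimes U\to U'$, whose kernel $W$ is spanned by the elements $X_i\otimes u_i$. The diagram $W$ again has a resolution of the form above, so $H_0(\mathcal P;W)=0$. The exact sequence
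$$H_1(\mathcal P;V\otimes U)\to H_1(\mathcal P;U')\to H_0(\mathcal P;W)$$
finishes the proof. ∎

*Proof of Theorem 5.1.* Put $s=s_1s_2$ and $\bar z=\sum s^{j_r}a_rb_r\in N^k$. Represent all classes by elements of $\Lambda$. Each monomial of $z$ then lies in some $C_F\otimes C_F$ with $F\in\mathcal P$.

Suppose $z\in y\mathcal L$. By Lemma 5.2, $\rho$ induces a map $H(C_y(P))\to H(\mathcal K)[y]$. Its target is torsion-free, so $\rho\kappa S(z)$ is divisible by $y$. By Lemma 5.3, the reduction of $\rho\kappa S(z)$ modulo $y$ is a nonzero multiple of $\bar z$. Since $N^k$ embeds in $H(\mathcal K)$, we get $\bar z=0$.

Conversely, suppose $\bar z=0$. Represent $z$ by the cycle $\sum_r (a_r\otimes b_r-s^{j_r}a_rb_r\otimes1)$. By Lemma 5.3, $\rho\mu(z)$ is a boundary in $C'$. By Lemma 5.4, $\mu(z)$ is a boundary in $P'$, hence in $C(P)$. The long exact sequence for multiplication by $y$ now shows that $\kappa S(z)\in yH(C_y(P))$. ∎

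### 5.5. The symplectic form and the 4-cycles

For a face $f$, let $\gamma_f\in N^1$ be its boundary cycle. Let $\ell_f$ be the 1-cochain with value $-1$ on each edge of $f$, and $0$ on the other edges.

**Proposition 5.5.** *The class $\omega=e\cdot1$ is a nondegenerate element of $\Lambda^2N^1$. The inverse form $\Omega$ on $N^1$ satisfies $\Omega(\gamma_f,\cdot)=\pm\frac12\ell_f$. In particular, $\Omega(\gamma_f,\gamma_{f'})$ is zero if $f$ and $f'$ share no edge, and nonzero if they share exactly one.*

*Proof.* The knot defines a closed walk on $G$. The element $\xi_j\cdot1\in\Lambda^1$, which we also write $\xi_j$, is the $j$-th oriented edge of this walk. So $\omega=\sum_{i<j}\xi_i\xi_j$ in $\Lambda^2$.

Let $Y$ be a function on the edges of the closed knot diagram, with successive values $Y_j$. Suppose that $Y_j-Y_{j-1}=\ell(\xi_j)$ for some cochain $\ell$. Since $\sum\xi_j=0$, contraction with $\ell$ gives
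$$\iota_\ell\,\omega=\sum_j(Y_{j-1}+Y_j)\,\xi_j .$$

First let $Y$ be the indicator function of a vertex circle. Then $\ell$ is the coboundary of that vertex, and the two passages through each crossing cancel in the sum. So $\omega\in\Lambda^2N^1$.

Next let $Y$ be $1$ on the diagram edges bordering $f$ at black vertices, $-1$ on those bordering $f$ at white vertices, and $0$ elsewhere. At a crossing $c$ of $f$, the two edges bordering $f$ are both incoming or both outgoing, and these cases alternate around $f$. In both cases the increments of $Y$ are given by $\ell_f$. The contribution of $c$ to the sum is $2g_c$ in the first case and $-2g_c$ in the second.

Hence $\iota_{\ell_f}\omega=\pm2\gamma_f$. The cycles $\gamma_f$ span $N^1$, and the assertions follow. ∎

As for hyperplane arrangements [Fa], call a nonzero $\gamma\in N^1$ *resonant* if $\gamma a=0$ for some $a\in N^2\smallsetminus\gamma N^1$.

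**Proposition 5.6.** *Suppose that any two 4-cycles of $G$ share at most one edge. Then the resonant classes are exactly the nonzero multiples of the 4-cycles.*

*Proof.* Let $Z$ be a 4-cycle, with successive oriented edges $t_1,\dots,t_4\in\Lambda^1$ starting at a vertex $v$. Put $\gamma=\sum t_i$. Let $t\in\Lambda^1$ be a path from $v$ to the root, so that $dt=x_v$. By the computation (3.1), the element
$$a=\sum_{i<j}t_it_j-2t\gamma$$
is a cycle. In $\Lambda^3$ we have $\gamma a=\sum_{i<j<l}t_it_jt_l=\pm\partial g_Z$. This is nonzero in $\Lambda^3$, so $a\notin\gamma N^1$. It is zero in $N^3$ by (5.1). So $\gamma$ is resonant.

Conversely, let $\gamma\ne0$ and suppose $\gamma a=0$ in $N^3$. Then $\gamma a=\sum_Z\lambda_Z\,\partial g_Z$ in $\Lambda^3$.

Suppose some $\lambda_Z$ is nonzero. Choose three edges of $Z$ and an edge $c\notin Z$. No 4-cycle contains $c$ together with two edges of $Z$. So the coefficient of these four edges in $\gamma\cdot\gamma a=0$ is $\pm\lambda_Z$ times the coefficient of $g_c$ in $\gamma$. Thus $\gamma$ is supported on $Z$, and is a multiple of it.

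Otherwise $a=\gamma b$ for some $b\in\Lambda^1$, and $0=da=-\gamma\,db$. For each edge $c$ occurring in $\gamma$, the equation $g_c\,db=0$ shows that $db$ involves only the dots at the ends of $c$. The cycle $\gamma$ contains two disjoint edges, so $db=0$. Hence $a\in\gamma N^1$. ∎

## 6. Main results

*Proof of Theorem 1.1.* The isomorphism $\varphi$ of Proposition 4.3 preserves the usual bigrading, and it commutes with $e$ by Proposition 3.1. It is therefore an isomorphism of triples. ∎

**Theorem 6.1.** *Let $G$ and $K$ be as in Section 5, and suppose that any two 4-cycles of $G$ share at most one edge. If the triples of $K$ and $K^r$ are isomorphic, then there is an automorphism $\sigma$ of $H_1(G;\mathbb Q)$ that permutes the lines spanned by the 4-cycles and satisfies*
$$\Omega(\sigma a,\sigma b)=-\Omega(a,b).$$

*Proof.* Exchanging black and white gives a diagram $D^r$ of $K^r$. It has the same complex as $D$ and the same product, and its operator is $-e$. Theorem 5.1 applies to both diagrams, with signs $s$ and $s'$ and lattices $\mathcal L$ and $\mathcal L'$.

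Let $\sigma$ be an isomorphism of triples. It preserves each $N^k$, and we scale it so that $\sigma(1)=1$. The element $1\otimes1$ lies in both lattices. By Theorem 5.1 with $k=0$, it is divisible by $y$ in neither. Hence $(\sigma\otimes\sigma)\mathcal L=\mathcal L'$.

Let $a\in N^i$ and $b\in N^j$ with $i+j\le3$. Then $a\otimes b-s^jab\otimes1$ lies in $y\mathcal L$. Applying $\sigma\otimes\sigma$, and then Theorem 5.1 for $D^r$, gives
$$s'^{\,j}\sigma(a)\sigma(b)=s^j\sigma(ab).$$
The case $a=1$, $j=1$ shows that $s=s'$. So $\sigma$ is multiplicative in degrees at most three.

By Proposition 5.6, $\sigma$ permutes the lines spanned by the 4-cycles. Finally, $\sigma(\omega)=\sigma(e\cdot1)=-e\cdot1=-\omega$. By multiplicativity and Proposition 5.5, the restriction of $\sigma$ to $N^1$ reverses $\Omega$. ∎

## 7. Calculation of an example

Start with three squares around a vertex. The vertices are $o$, $a_i$ and $b_i$ for $i\in\mathbb Z/3$, and the faces are
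$$f_i=(o,\ a_i,\ b_i,\ a_{i+1}).$$
Attach one more square along the outer edge $a_2b_2$. Attach a ladder of $2n$ squares by its end rung along the outer edge $a_3b_3$.

The resulting plane graph $G_n$ is simple, bipartite and 2-connected, and has $6n+12$ edges. Its 4-cycles are exactly its $2n+4$ bounded faces, and any two of them share at most one edge.

Let $J_n$ be the graph whose vertices are these faces, with two of them adjacent when they share an edge. It consists of the triangle $f_1f_2f_3$, with paths of lengths $0$, $1$ and $2n$ attached at $f_1$, $f_2$ and $f_3$. So $J_n$ has no nontrivial automorphism, and it has exactly one perfect matching.

*Proof of Theorem 1.2.* Let $K_n$ be the alternating link constructed from $G_n$. Its determinant is $\det(4-M)$, where $M$ is the adjacency matrix of $J_n$. Modulo 2, this is the number of perfect matchings of $J_n$. So the determinant is odd, and $K_n$ is a knot. Its diagram is reduced, prime and alternating, and is not that of a $(2,q)$ torus knot. Hence $K_n$ is hyperbolic [Me].

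Suppose that the triples of $K_n$ and $K_n^r$ are isomorphic, and let $\sigma$ be given by Theorem 6.1. By Proposition 5.5, two faces are adjacent in $J_n$ exactly when $\Omega$ pairs their cycles nontrivially. So the permutation of faces induced by $\sigma$ is an automorphism of $J_n$, and hence is the identity.

Thus $\sigma(\gamma_{f_i})=\lambda_i\gamma_{f_i}$ with $\lambda_i\in\mathbb Q$, for $i=1,2,3$. These three faces are pairwise adjacent and $\sigma$ reverses $\Omega$, so
$$\lambda_1\lambda_2=\lambda_2\lambda_3=\lambda_3\lambda_1=-1 .$$
Multiplying gives $(\lambda_1\lambda_2\lambda_3)^2=-1$, which is impossible in $\mathbb Q$. ∎
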